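\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\gs}{{\mathfrak s}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\ssw}{{\bf sw}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Correction terms of rational homology $3$-spheres in cyclic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

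\begin{abstract}
Let $K$ be a knot whose Alexander polynomial has no zero on the unit circle. We prove that the correction terms of its $n$-fold cyclic branched cover are asymptotically Gaussian, and that the spin correction term is linear in $n$ up to a bounded error, with slope a nontrivial concordance homomorphism.
\end{abstract}

\section*{Introduction}

In 2001 Nicolaescu \cite{N} completed the work of Meng--Taubes \cite{MT} and Turaev \cite{Tu} by expressing the Seiberg--Witten invariant of a rational homology sphere through its Reidemeister torsion and its Casson--Walker invariant. Floer theory later split this invariant into two summands \cite{OS1,Ru}. One is the Euler characteristic of the reduced Floer homology. The other is a multiple of the correction term $d$ of Ozsv\'ath and Szab\'o, the Heegaard Floer counterpart of Fr{\o}yshov's invariant \cite{Fr}. The second summand is the one that constrains smooth $4$-manifolds, and classical invariants do not determine it.

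The difference is already visible for the cyclic branched covers $\Sigma_n(K)$ of a knot. The growth of their homology is governed by a Mahler measure \cite{GS}, and Garoufalidis and Kricker \cite{GK} found the linear growth rate of their Casson--Walker invariant. Their correction terms have been used as concordance invariants by Manolescu--Owens \cite{MO}, Grigsby--Ruberman--Strle \cite{GRS}, Jabuka \cite{J} and, recently, Golla--Pinz\'on-Caicedo \cite{GP}, one degree $n$ at a time. To our knowledge, the dependence on $n$ has been understood only when the covers happen to be computable manifolds, such as Seifert spaces or double covers of alternating links.

In this paper we determine the asymptotic behavior for every knot whose Alexander polynomial does not vanish on the unit circle. If $\gs_n$ is the canonical spin structure of $\Sigma_n(K)$ and $\gs$ is a uniformly chosen $spin^c$ structure, then
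\[
d(\Sigma_n(K),\gs_n)=n\,\delta(K)+O(1),\qquad
\frac{d(\Sigma_n(K),\gs)-n\,\mu(K)}{\sqrt n}\Longrightarrow \mbox{Gaussian}.
\]
The slope $\delta$ is a concordance homomorphism which detects some topologically slice knots. The Gaussian is nondegenerate unless all the correction terms of $\Sigma_n(K)$ stay within a bounded distance of each other. Theorem \ref{th: main} is the precise statement. Nothing is assumed about the Floer homology of the covers.

The proof rests on a splitting theorem for correction terms (Theorem \ref{th: split}). Cut a rational homology sphere along a surface of arbitrary genus, $Y=O_1\cup O_2$, and close up both halves with a handlebody $H$. We show that
\[
\bigl|\,d(O_1\cup O_2)-d(O_1\cup -H)-d(H\cup O_2)\,\bigr|\leq C,
\]
where $C$ depends only on two pieces of linear information. These are the angles between three Lagrangian subspaces of the cohomology of the surface, and the $\ell^1$-cost of extending cocycles over $O_1$ and $O_2$. The size of the halves plays no role. For cyclic covers, the hypothesis on the Alexander polynomial makes cocycles decay exponentially away from the cut, and this controls both quantities. The same theorem yields a central limit theorem for a class of random Heegaard splittings (Theorem \ref{th: heeg}).

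The splitting theorem is modeled on Wall's non-additivity theorem \cite{W} and on the quasimorphisms which Gambaudo and Ghys \cite{GG} obtained from signatures. Its Floer theoretic ingredients are the mapping cone formula \cite{OS4,HL} and the bound on Alexander gradings by the Thurston norm \cite{Ni,NW}. The idea that rational genus limits the variation of correction terms is due to Ni and Wu \cite{NW}.

\bigskip

\noindent{\bf Notations and conventions.} Manifolds are compact, connected and oriented, and Floer homology has coefficients in $\bZ/2$. Cohomology is real unless indicated otherwise. A rational homology $3$-sphere is called a $\bQ HS$. The Thurston norm \cite{Th} of $u\in H^1(M)$ is denoted by $x(u)$. For $\gs\in Spin^c(Y)$ and $\gamma\in H_1(Y,\bZ)$ we abbreviate $\gs+\PD(\gamma)$ to $\gs+\gamma$. The symbol $O(1)$ stands for a quantity bounded independently of $n$.

\tableofcontents

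\section{The correction terms of rational homology spheres}

We collect the facts needed to state our result.

\subsection{Correction terms and Seiberg--Witten invariants}

Let $Y$ be a $\bQ HS$ and $\gs\in Spin^c(Y)$. Up to a universal additive constant, $d(Y,\gs)\in\bQ$ is the largest degree of a homogeneous element of $HF^-(Y,\gs)$ which is not $U$-torsion. By \cite{OS1} it is additive under connected sums and changes sign with the orientation. If $W$ is a negative definite cobordism from $Y$ to a $\bQ HS$ $Y'$, with $b_1(W)=0$, then
\begin{equation}
d(Y',\gt|_{Y'})\geq d(Y,\gt|_Y)+\frac{c_1(\gt)^2+b_2(W)}{4},\qquad\forall\,\gt\in Spin^c(W).
\label{eq: def}
\end{equation}
Up to an overall sign, the results of \cite{N} and \cite{Ru} combine to give
\begin{equation}
\ssw^0_Y(\gs)=\chi\bigl(HF_{red}(Y,\gs)\bigr)-\frac12\,d(Y,\gs),
\label{eq: sw}
\end{equation}
where $\ssw^0_Y$ is the modified Seiberg--Witten invariant of \cite{N}.

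\subsection{Cyclic branched covers}
\label{ss: covers}

Let $K\subset S^3$ be a knot and $F$ a Seifert surface of positive genus. Cutting $S^3$ open along $F$ produces a manifold $P$ with $\pa P=F_-\cup_K F_+$. The cover $\Sigma_n=\Sigma_n(K)$ consists of $n$ copies $P_1,\dots,P_n$ of $P$, where $F_+\subset P_i$ is identified with $F_-\subset P_{i+1}$ and the indices are taken mod $n$.

There is a unique spin structure $\gs_n$ on $\Sigma_n$ which restricts on each $P_i$ to the one inherited from $S^3$. To obtain it, pull back the spin structure of $S^3$ to the cyclic cover of the knot exterior and, for even $n$, twist it by the class dual to a lift of $F$. The result extends over the branch locus.

\begin{definition}
A knot is {\bf homologically hyperbolic} if its Alexander polynomial $\Delta_K$ has no zero on the unit circle.
\end{definition}

For such a knot every $\Sigma_n$ is a $\bQ HS$. The concordance classes containing such a knot form a subgroup ${\mathcal C}_h$ of the smooth concordance group. Here is our main result.

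\begin{theorem}
\label{th: main}
For every homologically hyperbolic knot $K$ there exist real numbers $\delta,\delta^+,\delta^-,\mu$ and $\sigma\geq0$ with the following properties.

\noindent (a) $d(\Sigma_n,\gs_n)=n\delta+O(1)$. The assignment $K\mapsto\delta(K)$ defines a homomorphism ${\mathcal C}_h\to\bR$, which is nonzero on some knots of Alexander polynomial $1$.

\noindent (b) $\max_\gs d(\Sigma_n,\gs)=n\delta^++O(1)$ and $\min_\gs d(\Sigma_n,\gs)=n\delta^-+O(1)$.

\noindent (c) If $\gs$ is uniformly distributed on $Spin^c(\Sigma_n)$, then $d(\Sigma_n,\gs)$ has mean $n\mu+O(1)$ and standard deviation $\sigma\sqrt n+O(1)$, and
\[
n^{-1/2}\bigl(d(\Sigma_n,\gs)-n\mu\bigr)
\]
converges in law to the normal distribution $N(0,\sigma^2)$.

\noindent (d) $\sigma>0$ if and only if $\delta^+>\delta^-$. This happens for the figure eight knot.
\end{theorem}

By (a), concordant homologically hyperbolic knots have the same spin correction terms up to an error bounded over all $n$. This includes the $n$ which are not prime powers, for which the cover of a concordance need not be a rational homology cobordism.

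\section{Surgery estimates}

\subsection{Dehn surgery}
\label{ss: dehn}

Let $J$ be an oriented knot in a $\bQ HS$ $Y$. Denote by $u_J$ the class in the first cohomology of its exterior which takes the value $1$ on the meridian. Attach a $2$-handle along $J$ with framing $\lambda$, to get a cobordism $W$ from $Y$ to $Y'$. The core of the handle and a rational Seifert surface form a class $[\hat J]\in H_2(W,\bQ)$. Set
\[
\theta:=[\hat J]\cdot[\hat J]=\pm u_J(\lambda),\qquad m(\gt):=\langle c_1(\gt),[\hat J]\rangle,\quad \gt\in Spin^c(W).
\]
If $\theta\neq0$, then $Y'$ is a $\bQ HS$ and $c_1(\gt)^2=m(\gt)^2/\theta$. We will use two known results.

\medskip

\noindent $\bullet$ {\em The genus bound} (\cite{Ni}, \cite[\S2]{NW}). The group $\widehat{HFK}(Y,J)$ is supported in Alexander gradings $|A|\leq h:=\frac12(x(u_J)+1)$. Hence $CFK^\infty(Y,J,\gs)$ has a model spanned by elements $[{\bf y},i,j]$ with $i\in\bZ$ and $|j-i|=|A({\bf y})|\leq h$. The operator $U$ lowers both $i$ and $j$ by $1$.

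\medskip

\noindent $\bullet$ {\em The mapping cone formula} (\cite[\S6]{OS4}; for the gradings see \cite[\S1]{HL}). Suppose $\theta>0$ and fix $\gs'\in Spin^c(Y')$. Up to the sign convention for $[\hat J]$, its extensions to $W$ can be listed as $(\gt_l)_{l\in\bZ}$ so that
\[
m(\gt_l)=2s_l-\theta,\qquad s_{l+1}=s_l+\theta.
\]
Put ${\mathbf C}_l=CFK^\infty(Y,J,\gt_l|_Y)$ and
\[
{\mathbf A}_l={\mathbf C}_l\{i\leq0,\ j\leq s_l\},\qquad {\mathbf B}_l={\mathbf C}_l\{i\leq 0\}\simeq CF^-(Y,\gt_l|_Y).
\]
Let ${\bf v}:{\mathbf A}_l\to {\mathbf B}_l$ be the inclusion. Let ${\bf h}:{\mathbf A}_l\to {\mathbf B}_{l+1}$ be the inclusion into ${\mathbf C}_l\{j\leq s_l\}$, followed by the standard $U$-equivariant homotopy equivalence of that complex with ${\mathbf B}_{l+1}$. For $L\gg0$ the cone of
\[
{\bf v}+{\bf h}:\bigoplus_{-L\leq l\leq L}{\mathbf A}_l\longrightarrow\bigoplus_{-L<l\leq L}{\mathbf B}_l
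\]
computes $HF^-(Y',\gs')$. The grading of ${\mathbf A}_l$ in the cone is that of ${\mathbf C}_l$, shifted by $m(\gt_l)^2/4\theta$ plus a universal constant.

\subsection{The effect of one surgery}

The point of the next lemma is that its constant is independent of $Y$ and of the order of $J$ in homology.

\begin{lemma}
\label{lemma: one}
For every $R\geq1$ there exists $C(R)$ such that, whenever
\[
x(u_J)\leq R,\qquad R^{-1}\leq|\theta|\leq R,\qquad |m(\gt)|\leq R,
\]
we have $\bigl|d(Y',\gt|_{Y'})-d(Y,\gt|_Y)\bigr|\leq C(R)$.
\end{lemma}

\begin{proof}
After reversing all orientations if necessary, we may assume $\theta>0$. Then $-W$ is a negative definite cobordism from $Y'$ to $Y$, and (\ref{eq: def}) gives
\[
d(Y',\gt|_{Y'})\leq d(Y,\gt|_Y)+R^3/4 .
\]
For the opposite inequality, number the extensions so that $\gt_0=\gt$. Then $|s_0|\leq R$ and $h\leq R$. Set
\[
k_l=\max(0,\lceil h-s_l\rceil)\quad(l\geq0),\qquad k_l=\max(0,\lceil h+s_l\rceil)\quad(l<0).
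\]
A generator with $i\leq0$ has $j\leq h$, and a generator with $j\leq s_l$ has $i\leq s_l+h$. Therefore, in homology, $U^{k_l}$ annihilates the cokernel of ${\bf v}|_{{\mathbf A}_l}$ when $l\geq0$, and that of ${\bf h}|_{{\mathbf A}_l}$ when $l<0$. Since $s_l=s_0+l\theta$,
\[
N:=\sum_{l\in\bZ}k_l\leq2(2R+1)(2R^2+1).
\]
Let $\beta\in H_*({\mathbf B}_0)$ be a homogeneous non-torsion class of maximal degree. Going to the right, choose homogeneous classes $\tilde a_l\in H_*({\mathbf A}_l)$ with
\[
{\bf v}\tilde a_0=U^{k_0}\beta,\qquad {\bf v}\tilde a_l=U^{k_l}{\bf h}\tilde a_{l-1}\quad(l\geq1).
\]
Going to the left, choose them with
\[
{\bf h}\tilde a_{-1}=U^{k_{-1}}\beta,\qquad {\bf h}\tilde a_l=U^{k_l}{\bf v}\tilde a_{l+1}\quad(l\leq-2).
\]
Define $a_l=U^{N-k_0-\cdots-k_l}\tilde a_l$ for $l\geq0$, and $a_l=U^{N-k_{-1}-\cdots-k_l}\tilde a_l$ for $l<0$. Then ${\bf h}a_{l-1}={\bf v}a_l$ for every $l$, and ${\bf v}a_0=U^N\beta$. Thus $(a_l)_{|l|\leq L}$ is a homogeneous non-torsion element in the kernel of ${\bf v}+{\bf h}$. It lifts to a homogeneous non-torsion class in the homology of the cone. We read off its degree from $a_0$ and find
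\[
d(Y',\gt|_{Y'})\geq d(Y,\gt|_Y)-2N-C_0,
\]
with $C_0$ a universal constant.
\end{proof}

\subsection{Splitting along a surface}

For a real $1$-cochain $c$ on a triangulated $3$-manifold $M$ set
\[
\|c\|=\sum_e {\rm val}(e)\,|c(e)|,
\]
where $e$ runs over the edges and ${\rm val}(e)$ is the number of triangles incident to $e$. If $c$ is a cocycle, then
\begin{equation}
x([c])\leq\|c\|.
\label{eq: norm}
\end{equation}
Indeed, an integral cocycle defines a map $M\to\bR/\bZ$ which is affine on simplices. The preimage of $1/2$ is a normal surface dual to $[c]$. It meets $e$ in $|c(e)|$ points, so it has a cell structure with $\|c\|/2$ edges, and $-\chi$ of each component is at most its number of edges. The general case follows by homogeneity and continuity.

Fix a handlebody $H$ of genus $g$ with boundary $S$. Fix also a triangulation of $S$, a norm $|\cdot|$ on $H^1(S)$, and a linear map $z$ which assigns to each class in $H^1(S)$ a cocycle representing it.

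Let $O$ be a $3$-manifold with $\pa O=\pm S$ for which $H^1(O)\to H^1(S)$ is injective. The image is a Lagrangian subspace $\Lambda(O)$, which we identify with $H^1(O)$. A {\em piece} is such a manifold together with a class $\gamma\in H_1(O,\bZ)$ and a spin structure whose restriction to $S$ extends over $H$. The extension over $H$ is unique.

\begin{definition}
A piece is {\bf $R$-tame} if it has a triangulation extending that of $S$ in which every $u\in\Lambda(O)$ is represented by a cocycle $\hat u$ with
\[
\hat u|_S=z(u),\qquad\|\hat u\|\leq R|u|,\qquad|\hat u(\gamma)|\leq R|u| .
\]
\end{definition}

Suppose that two pieces satisfy $\pa O_1=S=-\pa O_2$ and induce the same spin structure on $S$. Each of the manifolds $O_1\cup O_2$, $O_1\cup-H$, $H\cup O_2$ then has a spin structure. We twist these by $\gamma_1+\gamma_2$, $\gamma_1$, $\gamma_2$ respectively, and we omit the resulting $spin^c$ structures from the notation.

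\begin{theorem}
\label{th: split}
Let $\cK$ be a compact set of pairs $(\Lambda_1,\Lambda_2)$ of Lagrangians in $H^1(S)$ such that $\Lambda_1,\Lambda_2,\Lambda(H)$ are pairwise transverse. For every $R$ there exists $C=C(R,\cK)$ such that
\[
\bigl|\,d(O_1\cup O_2)-d(O_1\cup-H)-d(H\cup O_2)\,\bigr|\leq C
\]
for all $R$-tame pieces as above with $(\Lambda(O_1),\Lambda(O_2))\in\cK$.
\end{theorem}

\begin{proof}
By transversality the three closed manifolds are rational homology spheres. We will pass from the first to the connected sum of the other two by $g$ surgeries, each covered by Lemma \ref{lemma: one}.

\medskip

\noindent{\em Choosing the curves.} For $(\Lambda_1,\Lambda_2)\in\cK$ let $\pi_1,\pi_2$ be the projections associated with $H^1(S)=\Lambda_1\oplus\Lambda_2$. Using the intersection pairing, define
\[
\Theta(a,b)=\pi_1a\cdot b,\qquad a,b\in\Lambda(H).
\]
This form is symmetric, since $0=a\cdot b=\pi_1a\cdot\pi_2b-\pi_1b\cdot\pi_2a$. It is also nondegenerate: if $\Theta(a,\cdot)=0$, then $\pi_1a\in\Lambda(H)\cap\Lambda_1=0$, and so $a\in\Lambda_2\cap\Lambda(H)=0$.

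Since $SL_g(\bZ)$ is Zariski dense in $SL_g(\bR)$, there is an integral basis $e_1,\dots,e_g$ of $\Lambda(H)$ in which the leading principal minors $D_1,\dots,D_g$ of $\Theta$ are all nonzero. Set $D_0=1$. Handle slides realize every change of basis, so $e_i=\PD[\alpha_i]$ for some complete system of meridians $\alpha_1,\dots,\alpha_g\subset S$ of $H$. The form $\Theta$ depends continuously on $(\Lambda_1,\Lambda_2)$. After covering $\cK$ by finitely many smaller compact sets, we may thus assume that one system $\alpha$ serves for all of $\cK$, and that the $|D_j|$ are bounded away from $0$ and $\infty$. Below, ``bounded'' means bounded in terms of $R$, $\cK$ and $\alpha$.

Write $Y_0=O_1\cup (S\times[-1,1])\cup O_2$ and place $\alpha$ in $S\times\{0\}$. Let $Y_j$ be obtained by surgery on $\alpha_1,\dots,\alpha_j$ with the framings $\lambda_i$ given by $S$. Such a surgery attaches a $3$-dimensional $2$-handle along $\alpha_i$ to each side of $S$. Consequently
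\[
Y_g=(O_1\cup-H)\,\#\,(H\cup O_2).
\]

\noindent{\em Cohomology of the exterior.} Let $X=O_1\cup E\cup O_2$ be the exterior of $\alpha$, where $E\subset S\times[-1,1]$. A class $u\in H^1(X)$ is determined by its values $a_1,\dots,a_g$ on the meridians of the $\alpha_i$, and these values are arbitrary. Put $a=\sum a_ie_i$. With suitable orientations, the restrictions $u_i\in\Lambda(O_i)$ of $u$ satisfy $u_1-u_2=a$. Hence
\begin{equation}
u_1=\pi_1a,\qquad u_2=-\pi_2a,\qquad u(\lambda_i)=\pm\Theta(a,e_i).
\label{eq: ext}
\end{equation}
In particular $\pm\Theta$ is the linking matrix of $\alpha$, and every $Y_j$ is a $\bQ HS$.

Triangulate $E$ once and for all, extending the triangulation of $S\times\{\pm1\}$. Represent the classes in $H^1(E)$, linearly, by cocycles whose restrictions to these two surfaces lie in the image of $z$. This can be achieved by adding coboundaries. The representative of $u|_E$ then fits together with $\hat u_1$ and $\hat u_2$ to a cocycle representing $u$. By tameness, (\ref{eq: norm}) and (\ref{eq: ext}), there is a bounded constant $C_1$ with
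\begin{equation}
x(u)\leq C_1|a|,\qquad|u(\gamma_1+\gamma_2)|\leq C_1|a| .
\label{eq: xu}
\end{equation}

\noindent{\em The surgeries.} Consider the knot $J=\alpha_j$ in $Y_{j-1}$. The restriction $u$ of $u_J$ to $X$ is characterized by
\[
a_j=1,\qquad a_i=0\quad(i>j),\qquad\Theta(a,e_i)=0\quad(i<j).
\]
By Cramer's rule $|a|$ is bounded, and $|\theta|=|\Theta(a,e_j)|=|D_j/D_{j-1}|$. A norm minimizing surface for a multiple of $u$ can be capped off by meridian disks in the solid tori numbered $i\neq j$. So $x(u_J)\leq x(u)$, which is bounded by (\ref{eq: xu}).

The spin structure of $S$ extends over the disks bounded by the $\alpha_i$ in $H$. Hence the spin structure of $Y_0$ extends over the trace of all the surgeries, and it induces the prescribed one on $Y_g$. Twist this extension by the dual of $(\gamma_1+\gamma_2)\times[0,1]$ to obtain a $spin^c$ structure $\gt$. On the $j$-th handle,
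\[
m(\gt)=\pm2u(\gamma_1+\gamma_2),
\]
which is again bounded by (\ref{eq: xu}). Lemma \ref{lemma: one} now bounds $|d(Y_j,\gt)-d(Y_{j-1},\gt)|$. We sum over $j$ and use the additivity of $d$ under connected sums.
\end{proof}

\begin{remark}
Some uniformity assumption is needed. If $H,O_1,O_2$ are solid tori with meridians $(0,1)$, $(1,N)$, $(1,-N)$, then both capped halves are $S^3$, while $O_1\cup O_2=\pm L(2N,1)$ has a correction term $\pm(2N-1)/4$.
\end{remark}

\section{Correction terms in cyclic towers}

\subsection{Probabilistic preliminaries}

Let $\Omega$ be a set, and denote by $\Omega^+=\bigsqcup_{n\geq1}\Omega^n$ the set of nonempty words in $\Omega$. A function $X:\Omega^+\to\bR$ is {\em almost additive} if it is bounded on $\Omega$ and there is a constant $C$ with
\[
|X(vw)-X(v)-X(w)|\leq C,\qquad\forall\, v,w\in\Omega^+ .
\]
Cutting a word on both sides of a letter shows that changing one letter changes $X$ by a bounded amount. When $\Omega$ is a point, $X$ is a sequence, and Fekete's lemma gives $X_n=n\delta+O(1)$ for some $\delta$.

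Central limit theorems for such functions are well known; see \cite{BH,MS}. The version we need is proved in the Appendix.

\begin{lemma}
\label{lemma: clt}
Let $\Omega$ be a probability space and $X$ a measurable almost additive function. Denote by $X_n$ its restriction to $\Omega^n$, equipped with the product measure. There exist $\delta^\pm,\mu,\sigma$ such that
\[
{\rm ess\,sup}\,X_n=n\delta^++O(1),\qquad {\rm ess\,inf}\,X_n=n\delta^-+O(1),
\]
\[
\bE X_n=n\mu+O(1),\qquad\sqrt{\Var X_n}=\sigma\sqrt n+O(1),
\]
and $n^{-1/2}(X_n-n\mu)$ converges in law to $N(0,\sigma^2)$. Moreover, $\sigma>0$ if and only if $\delta^+>\delta^-$.
\end{lemma}

\subsection{Proof of Theorem \ref{th: main}}

We keep the notation of \S\ref{ss: covers}. The two examples mentioned in the theorem are postponed to \S\ref{ss: ex}. The rest takes four steps.

\bigskip

\noindent{\bf Step 1.} {\em Stacks are uniformly tame and transverse.} Let $O_n=P_1\cup\cdots\cup P_n$ be $\Sigma_n$ cut open along one copy of $F$. Its boundary is $S=F_-\cup_KF_+$, independently of $n$. Let $H$ be $F\times[0,1]$ with $\pa F\times[0,1]$ collapsed to $K$. Closing up $O_n$ with $H$ gives $\Sigma_n$. Gluing $O_n$ to $O_m$ by the map which interchanges $F_-$ and $F_+$ gives $\Sigma_{n+m}$.

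Put $V=H^1(F)$. Then $H^1(S)=V\oplus V$ and $\Lambda(H)$ is the diagonal. The restrictions $r_\pm:H^1(P)\to V$ are given by a Seifert matrix and its transpose. Thus $r_+-r_-$ is an isomorphism, and $\det(r_+-tr_-)$ is the Alexander polynomial up to a unit. We use $r_+-r_-$ to identify $H^1(P)$ with $V$, so that $r_+=\Gamma$ and $r_-=\Gamma-1$ for an endomorphism $\Gamma$.

An eigenvalue $\zeta$ of $\Gamma$ with real part $1/2$ would give a zero $\zeta/(\zeta-1)$ of $\Delta_K$ of modulus $1$. Hence $V=V_s\oplus V_u$, where the summands collect the generalized eigenspaces with ${\rm Re}\,\zeta<1/2$ and ${\rm Re}\,\zeta>1/2$. The operators
\[
A=\Gamma(\Gamma-1)^{-1}\ \mbox{ on }V_s,\qquad B=(\Gamma-1)\Gamma^{-1}\ \mbox{ on }V_u
\]
have spectral radii less than some $\rho<1$.

A class in $H^1(O_n)$ is a sequence $w_1,\dots,w_n\in V$ with $\Gamma w_i=(\Gamma-1)w_{i+1}$. The solutions are
\begin{equation}
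w_i=A^{i-1}(\Gamma-1)^{-1}a+B^{n-i}\Gamma^{-1}b,\qquad a\in V_s,\ b\in V_u .
\label{eq: sol}
\end{equation}
The boundary value of this solution is
\[
u=(r_-w_1,\,r_+w_n)=(a+B^nb,\ A^na+b).
\]
So $a$ and $b$ are components of $u$, the restriction to $S$ is injective, and
\begin{equation}
|w_i|\leq C_2(\rho^{\,i}+\rho^{\,n-i})|u|
\label{eq: decay}
\end{equation}
with $C_2$ independent of $n$ and $i$.

As $n\to\infty$ the Lagrangians $\Lambda_n=\Lambda(O_n)$ converge to $\Lambda_\infty=V_s\oplus V_u\subset V\oplus V$. Denote by $\Lambda_m'$ the image of $\Lambda_m$ under the interchange of the two factors. The set
\[
\cK=\{(\Lambda_n,\Lambda'_m);\ 1\leq n,m\leq\infty\}
\]
is compact. For finite $n,m$ the spaces $\Lambda_n,\Lambda_m',\Lambda(H)$ are pairwise transverse, because $\Sigma_n,\Sigma_m,\Sigma_{n+m}$ are rational homology spheres. Clearly $\Lambda_\infty,\Lambda_\infty',\Lambda(H)$ are pairwise transverse as well. Finally, $u\in\Lambda_n\cap\Lambda'_\infty$ forces $a=b=0$, and symmetrically $\Lambda_\infty\cap\Lambda'_m=0$. Thus $\cK$ satisfies the hypothesis of Theorem \ref{th: split}.

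Triangulate $S^3$ with $F$ as a subcomplex, and lift the triangulation to $O_n$. Since $H^1(F)=H^1(F,\pa F)$, we can represent the classes in $V$, linearly, by cocycles vanishing on $K$. Using these on $F_-$ and $F_+$ defines $z$. Next represent each $w\in H^1(P)$, linearly, by a cocycle $\hat w$ which restricts to the chosen representatives of $r_\pm w$ on $F_\pm$. The cocycles $\hat w_1,\dots,\hat w_n$ assemble to a cocycle $\hat u$ on $O_n$. It vanishes on the edges in $K$, and all other edges have valence bounded independently of $n$. By (\ref{eq: decay}),
\[
\|\hat u\|\leq C_3\sum_i|w_i|\leq C_4|u| .
\]

\bigskip

\noindent{\bf Step 2.} {\em Correction terms are almost additive.} Fix a finite set $\cD\subset H_1(P,\bZ)$. A word $\omega=\omega_1\cdots\omega_n\in\cD^n$ defines a class $\gamma_\omega\in H_1(O_n,\bZ)$, obtained by placing $\omega_i$ in $P_i$ and summing. Set
\[
D(\omega)=d(\Sigma_n,\gs_n+\gamma_\omega).
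\]
By (\ref{eq: decay}) we have $|\hat u(\gamma_\omega)|\leq\sum_i|w_i(\omega_i)|\leq C_5|u|$. The spin structure $\gs_n|_{O_n}$ induces one and the same spin structure on $S$ for all $n$, and it extends over $H$. So the pieces $(O_n,\gamma_\omega)$ are all $R$-tame for one $R=R(K,\cD)$. Theorem \ref{th: split} gives
\[
|D(\omega\omega')-D(\omega)-D(\omega')|\leq C,\qquad\forall\,\omega,\omega'\in\cD^+ .
\]

\bigskip

\noindent{\bf Step 3.} {\em The spin correction term.} Taking $\cD=\{0\}$, we obtain $d(\Sigma_n,\gs_n)=n\delta+O(1)$. The number $\delta$ is additive because $\Sigma_n(K\#K')=\Sigma_n(K)\#\Sigma_n(K')$, compatibly with the spin structures.

When $n$ is a power of $2$, the $n$-fold branched cover of a concordance is a $\bZ/2$-homology cobordism between $\bZ/2$-homology spheres \cite{CG}. It is therefore spin, and (\ref{eq: def}), applied in both directions, shows that $d(\Sigma_n,\gs_n)$ is a concordance invariant; compare \cite{MO,J}. Letting $n\to\infty$ through powers of $2$ proves the same for $\delta$.

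\bigskip

\noindent{\bf Step 4.} {\em Random $spin^c$ structures.} We will generate a uniform $spin^c$ structure from independent letters. Choose bases $H_1(F,\bZ)\cong\bZ^k\cong H_1(P,\bZ)$, and let $\iota_\pm$ be the matrices of the inclusions $F_\pm\subset P$. Then $H_1(\Sigma_n,\bZ)$ is the cokernel of
\[
M:\bZ^{kn}\to\bZ^{kn},\qquad(My)_i=\iota_+y_i-\iota_-y_{i-1},\quad i\in\bZ/n .
\]
Let $\Omega=[0,1)^k$ with Lebesgue measure. For $y\in\Omega^n$ define $\omega(y)=\lfloor My\rfloor$, with the integer part taken coordinatewise. The letters of $\omega(y)$ lie in a finite set $\cD$ independent of $n$.

The matrix $M$ induces an isomorphism of tori $\bR^{kn}/\bZ^{kn}\to\bR^{kn}/M\bZ^{kn}$. The target is tiled by unit cubes, one for each element of the cokernel. Hence the class $\gamma_{\omega(y)}$ is uniformly distributed in $H_1(\Sigma_n,\bZ)$. In other words,
\[
X(y):=D(\omega(y)),\qquad y\in\Omega^n,
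\]
has the law of $d(\Sigma_n,\gs)$ for uniform $\gs$.

For $y,y'\in\Omega^+$, the words $\omega(yy')$ and $\omega(y)\omega(y')$ differ in at most two letters. By Step 2, $X$ is almost additive. Parts (b), (c) and the equivalence in (d) now follow from Lemma \ref{lemma: clt}. \qed

\subsection{Two examples}
\label{ss: ex}

\begin{proposition}
Let $T$ be the right handed trefoil. For one of the two choices of clasp, the untwisted Whitehead double $K$ of $T$ satisfies $\delta(K)\leq-1$.
\end{proposition}

\begin{proof}
Let $K_0\cup c\cup\eta$ be the Borromean rings. Performing $+1$ surgery on $c$, and tying the strands through $\eta$ into $T$ without twisting, turns $K_0$ into such a double $K$. We have $\Delta_K=1$.

In the $n$-fold cover of $S^3$ branched over $K_0$, the curves $c$ and $\eta$ lift to a closed chain of unknots $\eta_1,c_1,\eta_2,c_2,\dots,\eta_n,c_n$, in which the $c_i$ have pairwise linking numbers zero. To get $\Sigma_n(K)$ we tie the strands through each $\eta_i$ into $T$ and perform $+1$ surgery on each $c_i$. For $n\geq2$ the tying turns $c_i$ into $T\#T$, and the $\lfloor n/2\rfloor$ curves with even index form a split link. Surgery on these gives a connected sum of copies of $S^3_{+1}(T\#T)$, each with correction term $-2$ by \cite{OS2}. The remaining surgeries form a cobordism with intersection form $\langle1\rangle\oplus\cdots\oplus\langle1\rangle$. By (\ref{eq: def}), $d(\Sigma_n(K))\leq-2\lfloor n/2\rfloor$.
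\end{proof}

\begin{proposition}
The figure eight knot satisfies $\delta^+-\delta^-\geq1/5$.
\end{proposition}

\begin{proof}
Here $\Delta_K=3-t-t^{-1}$ has no zero on the unit circle. The manifold $\Sigma_n$ is the double branched cover of the closure of the alternating braid $(\sigma_1\sigma_2^{-1})^n$; see \cite{MV}. Its Goeritz form is
\[
w^TQw=\sum_{i\in\bZ/n}w_i^2+\sum_{i\in\bZ/n}(w_i-w_{i+1})^2 .
\]
By \cite[\S3]{OS3}, the $spin^c$ structures correspond to the classes mod $2Q\bZ^n$ of vectors $\kappa$ with odd entries. For one orientation, $d$ is the maximum of $(n-\kappa^TQ^{-1}\kappa)/4$ over the class.

The class of $(1,\dots,1)$ consists of the vectors $Qw$ with all $w_i$ odd. The minimum of $w^TQw$ over these is $n$, so $d=0$ for this class. For even $n$ the vector $\kappa_i=(-1)^i$ satisfies $Q\kappa=5\kappa$, so its class has $d\geq n/5$.
\end{proof}

This completes the proof of Theorem \ref{th: main}.

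\subsection{Monotone Heegaard splittings}

The splitting theorem applies to non-periodic stacks as well. Fix a handlebody $H$ with boundary $S$, a spin structure $\eps$ on $H$, and a quadratic form $q$ on $H^1(S)$ which vanishes on $\Lambda(H)$. Adapting the terminology of \cite{LW}, we call an orientation preserving diffeomorphism $\varphi$ of $S$ {\em monotone} if it preserves $\eps|_S$ and
\[
q(\varphi^*u)>q(u),\qquad\forall\, u\neq0 .
\]
This property is unaffected by composition with elements of the Torelli group.

For a word $w=\varphi_1\cdots\varphi_n$ in such maps, let $Y_w$ be obtained by stacking their mapping cylinders between $H$ and $-H$. We stack them so that a cohomology class equal to $u_{j-1}$ on level $j-1$ equals $u_j=\varphi_j^*u_{j-1}$ on level $j$. The spin structure $\eps$ extends over $Y_w$.

\begin{theorem}
\label{th: heeg}
Let $\Omega$ be a finite set of monotone diffeomorphisms. Then every $Y_w$ is a $\bQ HS$, and $w\mapsto d(Y_w,\eps)$ is almost additive on $\Omega^+$. In particular, all the conclusions of Lemma \ref{lemma: clt} hold for it, for any probability measure on $\Omega$.
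\end{theorem}

\begin{proof}
By compactness there is $c>0$ such that
\[
q(u_j)-q(u_{j-1})\geq c\,(|u_{j-1}|^2+|u_j|^2)
\]
across every cylinder. Let $O_1$ be the union of $H$ and the cylinders of $w$. A class on $O_1$ has $q(u_0)=0$. It follows that $q(u_j)\geq c|u_j|^2$ for $j\geq1$, and that $q(u_j)\geq(1+c')q(u_{j-1})$ for some fixed $c'>0$. Hence $|u_j|\leq C\rho^{\,n-j}|u_n|$ for some $C$ and $\rho<1$ depending only on $\Omega$.

Triangulate $H$ and the finitely many cylinders, extending the triangulation of $S$. Choose cocycles on them which depend linearly on the class and restrict to $z(u_j)$ on level $j$. The exponential decay shows that the pieces $O_1$, with $\gamma=0$, are uniformly tame. Also $q\geq c|\cdot|^2$ on $\Lambda(O_1)$.

In the same way, the unions $O_2$ of the cylinders of a word $w'$ with $-H$ are uniformly tame, and $q\leq-c|\cdot|^2$ on $\Lambda(O_2)$. The pairs of Lagrangians satisfying these two inequalities form a compact set. Since $q$ vanishes on $\Lambda(H)$, the transversality hypothesis of Theorem \ref{th: split} holds on it. That theorem bounds $|d(Y_{ww'})-d(Y_w)-d(Y_{w'})|$.
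\end{proof}

\section{Final comments}

When the covers $\Sigma_n$ are L-spaces, as they are for the figure eight knot, (\ref{eq: sw}) turns Theorem \ref{th: main} into a statement about Seiberg--Witten invariants. By \cite{N}, it then says that the coefficients of the Reidemeister--Turaev torsion ${\mathcal T}$ of $\Sigma_n$ are asymptotically Gaussian. In terms of the Fourier transform used in that paper, Parseval's identity gives
\[
\sum_{\chi\neq1}|\widehat{\mathcal T}(\chi)|^2=\Bigl(\frac{\sigma^2}{4}\,n+O(\sqrt n)\Bigr)\,|H_1(\Sigma_n,\bZ)|^2 .
\]

Our results are asymptotic. They give no formula for an individual correction term comparable to the formula of \cite{N}, and we do not know whether $\delta(K)$ is always rational.

We have not been able to remove the hypothesis on $\Delta_K$. A zero on the unit circle produces solutions of the recursion in Step 1 which do not decay, and the stacks cease to be uniformly tame. For a similar reason, Theorem \ref{th: heeg} does not cover the random Heegaard splittings of Dunfield and Thurston \cite{DT}. There the Lagrangians of the past and the future are transverse at most times, but not uniformly so.

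\appendix

\section{Proof of the probabilistic lemma}

\noindent{\bf Proof of Lemma \ref{lemma: clt}.} The sequences ${\rm ess\,sup}\,X_n$, ${\rm ess\,inf}\,X_n$ and $\bE X_n$ are almost additive. This yields $\delta^\pm$ and $\mu$. For $w\in\Omega^n$ put $Z(w)=X(w)-\bE X_n$. Then $Z$ is almost additive with constant $2C$. Let $\sigma_n$ be the $L^2$-norm of its restriction $Z_n$ to $\Omega^n$.

Split a word of length $kL$ into blocks $w_1,\dots,w_k$ of length $L$. Reassemble it in rounds, merging adjacent pairs of blocks in each round. Round $r$ consists of at most $k/2^{r-1}$ mergers. The errors in the additivity of $Z$ created in one round are independent, have mean zero, and are bounded by $2C$. Therefore
\begin{equation}
\Bigl\|Z_{kL}-\sum_{j=1}^kZ(w_j)\Bigr\|_{L^2}\leq\sum_{r\geq1}2C\sqrt{k/2^{r-1}}\leq7C\sqrt k .
\label{eq: dyadic}
\end{equation}
For fixed $L$, appending fewer than $L$ letters changes $Z$ by a bounded amount. So every limit point of $\sigma_n/\sqrt n$ lies within $7C/\sqrt L$ of $\sigma_L/\sqrt L$. As $L$ is arbitrary, $\sigma=\lim\sigma_n/\sqrt n$ exists, and
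\begin{equation}
|\sigma_L-\sigma\sqrt L|\leq7C,\qquad\forall L .
\label{eq: sd}
\end{equation}
By the classical central limit theorem, $(kL)^{-1/2}\sum_jZ(w_j)$ converges in law to $N(0,\sigma_L^2/L)$ as $k\to\infty$. By (\ref{eq: dyadic}), this variable is within $7C/\sqrt L$ of $(kL)^{-1/2}Z_{kL}$ in $L^2$. Letting $L\to\infty$, we conclude that $n^{-1/2}Z_n$ converges in law to $N(0,\sigma^2)$.

If $\delta^+=\delta^-$, the $Z_n$ are uniformly essentially bounded, and $\sigma=0$. Suppose $\delta^+>\delta^-$. Then for some $L$ there are two subsets of $\Omega^L$, each of measure at least $p>0$, such that all values of $X$ on the first exceed all values on the second by at least $4C+1$. Cutting on both sides of $w_j$ shows that
\[
G_j:=\bE(X_{kL}\mid w_j)
\]
is within $2C$ of $X(w_j)$ plus a constant. Two independent copies of $G_j$ thus differ by at least $1$ with probability at least $2p^2$, and so $\Var G_j\geq p^2$. The variables $G_j-\bE G_j$ are the projections of $Z_{kL}$ onto mutually orthogonal subspaces of $L^2$. Hence $\sigma_{kL}^2\geq kp^2$, and $\sigma>0$ by (\ref{eq: sd}). \qed

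\end{document}
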